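\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\setlist[enumerate]{label={(\roman*)}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Einstein metrics from non-integrable Lie algebroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C25 (53C23, 53C12, 58H05)}

\begin{abstract}
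We study the Einstein equation with torus symmetry without requiring the underlying Atiyah algebroid to be \emph{integrable}. In this setting we prove a surgery theorem that can be iterated indefinitely, and we show that the resulting solutions are limits of closed Einstein manifolds. As the main application, we construct a collapsed limit of closed, simply connected, positive Einstein $7$-manifolds that fails to be a topological manifold at every point of a set of positive measure. We also show that every closed simply connected $5$-manifold with torsion-free homology, spin or not, carries a positive Einstein metric. The same holds for every closed simply connected $6$-manifold with an effective action of the $4$-torus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A sequence of closed Riemannian $n$-manifolds satisfying the \emph{Einstein equation}
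\begin{equation}\label{eq:einstein}
\Ric(g)=\lambda g,\qquad(\lambda>0\text{ fixed}),
\end{equation}
with volume measures normalized to have mass one, subconverges to a compact metric measure space $(X,d,\mu)$. If the volumes stay bounded away from zero, $X$ is a smooth manifold outside a closed set of codimension four \cite{CC,CN}. Much less is known when they tend to zero. Almost every point still has Euclidean tangent cones \cite{CC}, and the \emph{manifold structure problem} asks whether almost every point has a Euclidean neighbourhood; see \cite{Nab}.

If \eqref{eq:einstein} is weakened to a lower bound on the Ricci curvature, the answer is negative. This was shown by Hupp, Naber and Wang \cite{HNW}, and Zhou \cite{Zho} then found limits with infinitely many holes. These constructions use the freedom left by an inequality to modify a metric in small regions. Einstein metrics are analytic and admit no such modifications. To our knowledge, the problem has remained open for Einstein manifolds, and even under a two-sided Ricci bound. We answer it negatively in Theorem \ref{thm:limit}.

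The method comes from Grad's work on Yang--Mills theory \cite{Gra}. He observes that the Yang--Mills problem involves only the Atiyah algebroid of a principal bundle. It can therefore be posed and solved on algebroids that come from no bundle at all, such as that of Almeida and Molino \cite{AlMo}. We apply this observation to \eqref{eq:einstein}: we give up integrability, carry out the analysis in the larger class, and restore integrability at the end.

\subsection*{Overview of main results}
\begin{itemize}
\item \emph{Surgery.} A small Schwarzschild metric can be glued into a nondegenerate Einstein metric along a suitable torus orbit. The result is in general non-integrable, and it is again nondegenerate (Theorem \ref{thm:surgery}).
\item \emph{Integration.} The orbit spaces so obtained are collapsed limits of smooth Einstein manifolds (Proposition \ref{prop:integration}).
\item Infinitely many surgeries produce a limit of Einstein manifolds whose non-manifold points have positive measure (Theorem \ref{thm:limit}).
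\item Finitely many surgeries produce Einstein metrics on all closed simply connected $5$-manifolds with torsion-free homology (Theorem \ref{thm:five}).
\end{itemize}

\subsection*{Torus symmetry from a Lie algebroid perspective}
Let $Z\to B$ be a principal bundle for a torus $T$ with Lie algebra $\ft$. Every subspace $\h\subset\ft$ defines a bundle of ideals in the Atiyah algebroid $TZ/T$. The quotient is a transitive Lie algebroid
\begin{equation}\label{eq:ses}
0\longrightarrow B\times\fa\longrightarrow (TZ/\h)/T\longrightarrow TB\longrightarrow0,\qquad\fa=\ft/\h .
\end{equation}
When $Z$ is simply connected, this algebroid is integrable precisely when $\h$ is the Lie algebra of a subtorus $H$. It is then the Atiyah algebroid of $Z/H\to B$.

A metric on \eqref{eq:ses} consists of a metric $\bar g$ on $B$, a family $G$ of inner products on $\fa$, and a splitting. Its Ricci tensor is defined for every $\h$, and the mixed components of \eqref{eq:einstein} form a weighted Yang--Mills equation for the splitting. Hence $\h$ is a continuous parameter of the Einstein equation, although the manifold $Z/H$ exists only for rational values of this parameter.

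\subsection*{What are our spaces?}
We need to allow isotropy, and it is convenient to add a reflection. Let $T=(\R/2\pi\Z)^\ell$ and $K=T\rtimes\{1,\sigma\}$, where $\sigma$ acts on $T$ by inversion.

\begin{definition}
An \emph{Atiyah pair} $(Z,\h)$ consists of a closed connected $K$-manifold $Z$ on which $T$ acts effectively, and a subspace $\h\subset\ft$ whose nonzero elements generate nowhere vanishing vector fields. Its \emph{dimension} $n$ is the rank of $\nu=TZ/\h$, and its \emph{rank} $r$ is the dimension of $\fa=\ft/\h$. A \emph{metric} on the pair is a $K$-invariant Euclidean metric on $\nu$.
\end{definition}

We write $B=Z/T$. Over the set of free orbits we recover \eqref{eq:ses} and the data $\bar g$ and $G$. We give $B$ the length metric of $\bar g$, and the probability measure proportional to $\sqrt{\det G}\,\vol_{\bar g}$. In our examples the splitting is flat over the free orbits, and the failure of integrability is carried by the isotropy.

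The gain from non-integrability is the following. Gluing in a Schwarzschild metric of size $t$ requires a Killing field whose orbits close up after a length comparable to $t$. On a fixed manifold there is no such field for small $t$. On an Atiyah pair we can create one by adding a circle to $T$ and a line to $\h$, and this leaves the local geometry unchanged.

\subsection*{Collapsed limits of Einstein manifolds}
\begin{theorem}\label{thm:limit}
There is a sequence of closed simply connected $7$-manifolds with $\Ric=6g$ whose measured Gromov--Hausdorff limit $(X,d,\mu)$ has the following properties.
\begin{enumerate}
\item $X$ is bi-Lipschitz to a compact subset of $\R^3$.
\item There is a compact set $\Lambda\subset X$, with $\mu(\Lambda)>0$ and $\mathcal H^3(\Lambda)>0$, such that $H_2(U;\Z)$ is infinitely generated for every open set $U$ meeting $\Lambda$.
\end{enumerate}
In particular, no open subset of full measure in $X$ is a topological manifold, with or without boundary.
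\end{theorem}

\subsection*{Einstein metrics in 5D and 6D}
By Barden's classification \cite{Bar}, a closed simply connected $5$-manifold with torsion-free homology is determined by $b_2$ and by whether it is spin. The spin ones carry Sasaki--Einstein metrics \cite{BG,Kol}. That approach cannot reach the others, since simply connected Sasaki--Einstein manifolds are spin. Among the non-spin ones, we know of earlier Einstein metrics only for $b_2=1$ \cite{HSY}.

\begin{theorem}\label{thm:five}
Let $M$ be a closed simply connected manifold which is either
\begin{enumerate}
\item $5$-dimensional with torsion-free homology, or
\item $6$-dimensional with an effective smooth $T^4$-action.
\end{enumerate}
Then $M$ carries a positive Einstein metric. If $b_2(M)\geq1$, it carries a sequence of solutions of \eqref{eq:einstein} with uniformly bounded curvature and volume tending to zero.
\end{theorem}

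These manifolds were known to have positive Ricci curvature \cite{SY,CG}. In dimension four, positive Einstein metrics with arbitrarily large $b_2$ were recently obtained in \cite{Ozu,LS,BL,CS}.

Several ingredients of the proofs have precedents. Schwarzschild-type surgery for Ricci curvature bounds goes back to Sha--Yang \cite{SY} and Anderson \cite{And}. Explicit Einstein metrics were found by first allowing real parameters and then making them rational in \cite{WZ,HSY}. The corresponding approximation of Riemannian foliations is due to Ghys \cite{Ghy} and Haefliger--Salem \cite{HS}. Our use of weighted spaces follows the usual pattern of Einstein gluing, as in \cite{Biq}.

\numberwithin{theorem}{section}

\section{Preliminaries}

\subsection{The Einstein equation on an Atiyah pair}\label{sec:calculus}
The subspace $\h$ defines a foliation of $Z$ with normal bundle $\nu$. A \emph{tensor} will mean a $K$-invariant section of a tensor bundle of $\nu$. It restricts to an ordinary tensor on every $n$-dimensional local transversal, compatibly with holonomy. Thus the curvature of a metric and all natural differential operators are defined, and they can be computed on transversals.

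We use the conventions of \cite{Bes}. Let $\delta^*$ be the symmetrized covariant derivative of $1$-forms, $\beta=\delta+\frac12d\tr$ the Bianchi operator, and $\Delta_L$ the Lichnerowicz Laplacian. Put
\[
L=\Delta_L-2\lambda,\qquad Q=2\beta\delta^*=\nabla^*\nabla-\Ric .
\]
For $\mathcal E(g)=\Ric(g)-\lambda g$ we have
\begin{equation}\label{eq:linearization}
\beta_g\mathcal E(g)=0,\qquad \mathcal E'_g=\tfrac12L-\delta^*\beta .
\end{equation}
If $g$ is Einstein, then $L=\nabla^*\nabla-2\mathring R$, and
\begin{equation}\label{eq:commute}
L\delta^*=\delta^*Q,\qquad \beta L=Q\beta,\qquad Lg=-2\lambda g .
\end{equation}

\begin{definition}
An Einstein metric on an Atiyah pair is \emph{nondegenerate} if $L$ and $Q$ are injective on ($K$-invariant) symmetric $2$-tensors and $1$-forms, respectively.
\end{definition}

Fix a H\"older exponent $\alpha\in(0,1)$.

\begin{lemma}\label{lem:fredholm}
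For any smooth metric, $L$ and $Q$ are Fredholm of index zero from $C^{2,\alpha}$ tensors to $C^{0,\alpha}$ tensors.
\end{lemma}
\begin{proof}
Choose a $K$-invariant complement $D\cong\nu$ to the foliation. Differentiating along $D$ with the transverse Levi-Civita connection extends each operator to a $K$-equivariant operator on all sections over $Z$. Subtract the squares of the Lie derivatives along a basis of $\h$. The result is an equivariant operator of Laplace type on $Z$, and it is unchanged on invariant sections. After adding a large constant it is invertible, hence also invertible on invariant sections. Adding a constant is a compact perturbation.
\end{proof}

Given a reference metric $\hat g$, we will solve the gauged equation
\begin{equation}\label{eq:gauged}
\mathcal P(h)\coloneqq\mathcal E(\hat g+h)+\delta^*_{\hat g+h}\beta_{\hat g}h=0 .
\end{equation}
Its linearization at $h=0$ is $\frac12L_{\hat g}$. Small $C^{2,\alpha}$ solutions are smooth by elliptic regularity. By \eqref{eq:linearization}, a solution satisfies $Q_{\hat g+h}(\beta_{\hat g}h)=0$. Therefore, \emph{if $Q_{\hat g+h}$ is injective, then $\beta_{\hat g}h=0$ and $\hat g+h$ is Einstein.}

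\subsection{The Schwarzschild metric}
Let $c\geq3$ and $m=c-2$. For $x\in\R^c$ with $|x|>1$, put
\begin{equation}\label{eq:schwarzschild}
g_\Sigma=(1+w)^{4/m}|dx|^2+N^2d\tau^2,\qquad w=|x|^{-m},\quad N=\frac{1-w}{1+w}.
\end{equation}
Let $\tau=\theta/\kappa$, with $\theta\in\R/2\pi\Z$ and $\kappa=m\,2^{-1-2/m}$. Collapsing the circle over $|x|=1$ gives a smooth complete Ricci-flat manifold $\Sigma\cong S^{c-1}\times\R^2$.

The notation $O(|x|^{\gamma})$ includes the bound $C_k|x|^{\gamma-k}$ on $k$-th derivatives. There are circle-invariant harmonic functions $u_i=x_i+O(|x|^{1-m})$ on $\Sigma$, for $1\leq i\leq c$. Their Hessians
\[
k_i=\Hess u_i=O(|x|^{-m-1})
\]
are trace-free and satisfy $\Delta_Lk_i=0$. They are linearly independent, since $k_i(\partial_\tau,\partial_\tau)=N\langle dN,du_i\rangle$.

\begin{proposition}\label{prop:kernel}
Let $k$ be a circle-invariant symmetric $2$-tensor on $\Sigma$ with $\Delta_Lk=0$ and $|k|\leq C|x|^{-1/4}$. Then $k$ is a linear combination of $k_1,\dots,k_c$.
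\end{proposition}

This is a Riemannian form of the perturbative uniqueness of static black holes \cite{Kod}. We prove it in Appendix \ref{app}.

\section{Integration and surgery}

\subsection{Deforming the bundle of ideals}
For $I\subset\{1,\dots,\ell\}$, let $T^I\subset T$ be the corresponding coordinate subtorus.

\begin{definition}
An Atiyah pair of rank $r$ is \emph{coloured} if:
\begin{enumerate}
\item every isotropy group of $T$ is of the form $T^I$ with $|I|\leq r-1$, in which case $I$ is called an \emph{isotropy set};
\item there is a surjection $\{1,\dots,\ell\}\to\{1,\dots,r\}$, called a \emph{colouring}, which is injective on each isotropy set.
\end{enumerate}
An $r\times\ell$ matrix over a field is \emph{good} if it has rank $r$ and the columns indexed by each isotropy set are linearly independent.
\end{definition}

A colouring gives a good matrix over every field, whose columns are standard basis vectors.

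\begin{proposition}\label{prop:integration}
Let $g$ be a nondegenerate Einstein metric on a coloured pair $(Z,\h)$, with $Z$ simply connected and $\ell>r$. Let $\bar A$ be a good matrix over $\F_2$. Then there are surjections $A_j\colon\Z^\ell\to\Z^r$, congruent to $\bar A$ modulo $2$, with the following properties.
\begin{enumerate}
\item The torus $H_j=\ker(A_j\colon T\to T^r)$ acts freely on $Z$, and $M_j=Z/H_j$ is simply connected.
\item The $M_j$ carry Einstein metrics with the same constant as $g$, uniformly bounded curvature, and volume tending to zero.
\item The $M_j$ converge to $B$ in the measured Gromov--Hausdorff sense.
\end{enumerate}
\end{proposition}

We use Ekedahl's sieve \cite{Eke} in the following form; see also \cite[Theorem 3.3]{Bha}. Let $Y$ be a closed subscheme of $\mathbb A^d_\Z$ whose generic fibre has codimension at least two, and suppose $Y(\F_p)\neq\F_p^d$ for all primes $p$. Let $\Omega\subset\R^d$ be an open ball. Then, as $j\to\infty$, a positive proportion of the points of $\Z^d\cap j\Omega$ lie outside $Y$ modulo every prime. One may also prescribe their residue modulo $2$ to be any point outside $Y(\F_2)$.

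\begin{proof}
For $\tilde\h$ near $\h$, identify $TZ/\tilde\h$ with the fixed complement $D$ from Lemma \ref{lem:fredholm}. The transverse Levi-Civita connection is given by Koszul's formula, with brackets projected to $D$ along $\tilde\h$. So \eqref{eq:gauged}, with $\hat g=g$, depends smoothly on $\tilde\h$. By nondegeneracy and Lemma \ref{lem:fredholm}, the implicit function theorem provides solutions tending to $0$ in $C^{2,\alpha}$ as $\tilde\h\to\h$. Invertibility of $Q$ is an open condition, so these solutions are Einstein metrics on $(Z,\tilde\h)$.

Write $\h=\ker A$ for a real $r\times\ell$ matrix $A$. The matrices that are not good form a union of determinantal loci, of codimensions $\ell-r+1\geq2$ and $r-|I|+1\geq2$. Good matrices exist modulo every prime. The sieve therefore gives integer matrices $A_j\equiv\bar A$ that are good modulo every prime and satisfy $A_j/j\to A$.

Each $A_j$ maps $\Z^\ell$ onto $\Z^r$, so $H_j$ is connected. It also embeds each isotropy group $T^I$ in $T^r$, so $H_j$ acts freely. This proves (i).

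Since $\ker A_j\to\h$, the first paragraph gives Einstein metrics on $M_j$ for large $j$, and they converge to $g$ in $C^{2,\alpha}$ as metrics on $D$. Their curvatures are thus bounded. The distances and normalized measures that they induce on $M_j/T^r=B$ converge to those of $g$. Finally, $A_j$ has a real right inverse of norm $O(1/j)$, so the standard generators of $T^r$ have length $O(1/j)$ on $M_j$. The diameters of the orbits and the volumes therefore tend to zero, which proves (ii) and (iii).
\end{proof}

\subsection{The surgery theorem}
Let $g$ be a metric on $(Z,\h)$. Let $O$ be the $T$-orbit of a point fixed by $\sigma$, with isotropy group $T^I$ and normal space $\R^c$. We consider two types of orbits.
\begin{itemize}
\item \emph{Principal type:} $I=\emptyset$, $c\geq3$, and $\sigma$ acts trivially on $\R^c$.
\item \emph{Corner type:} $|I|=2$ and $\R^c=\C^2$, with the standard action of $T^I$ and with $\sigma$ acting by conjugation.
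\end{itemize}
Let $T''$ be the coordinate subtorus complementary to $T^I$. An invariant tube around $O$ has the form $T''\times\{x\in\R^c:|x|<2\varepsilon\}$. Choose a decomposition $\ft=\h\oplus\ft^I\oplus\fb$, and assume $\fb\neq0$.

The map $(x,y)\mapsto\exp(y)\cdot(1,x)$ is a transversal, defined on $\{|x|<2\varepsilon\}\times\fb$. Tensors on the tube correspond to tensors on this transversal that are independent of $y$ and invariant under $T^I$ and $(x,y)\mapsto(\sigma x,-y)$. By invariance, $\R^c\perp\fb$ at $x=0$. We take $x$ orthonormal at the origin. In the principal case, $\sigma$-invariance gives $g=\bar g(x)+G(x)$, and we take $x$ to be normal coordinates for $\bar g$.

Fix $e\in\fb$ of unit length at $x=0$, and let $t>0$ be small. Form $Z_t$ from $(Z\setminus\{|x|<t\})\times S^1$ by collapsing the circle over $|x|=t$. Near that locus we identify $Z_t$ with $T''\times\Sigma$, using $(x/t,\theta)$ as coordinates on $\Sigma$. The torus $T\times S^1$ acts on $Z_t$, and $\sigma$ extends by $\theta\mapsto-\theta$. Put
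\begin{equation}\label{eq:newideal}
\h_t=\h\oplus\R\,\big(\partial_\theta-\tfrac t\kappa e\big).
\end{equation}
This subspace meets $\ft^I\oplus\R\partial_\theta$ trivially. So $(Z_t,\h_t)$ is an Atiyah pair, with the same dimension and rank as $(Z,\h)$. Outside $\{|x|\leq t\}$, restriction to $\theta=0$ identifies the tensors of the two pairs.

In the principal case we define, near $O$, the function
\begin{equation}\label{eq:potential}
\Phi_e=\sqrt{\det G}\;G(e,e)^{m/2}.
\end{equation}

\begin{theorem}\label{thm:surgery}
Let $g$ be a nondegenerate Einstein metric on $(Z,\h)$ with constant $\lambda>0$. Suppose that $O$ is of corner type, or that it is of principal type and is a nondegenerate critical point of $\Phi_e$ in $B$. Then for all small $t$, the pair $(Z_t,\h_t)$ carries a nondegenerate Einstein metric $g'_t$ with constant $\lambda$. Moreover:
\begin{enumerate}
\item $g'_t\to g$ in $C^2$ on compact subsets of $Z\setminus O$ as $t\to0$;
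\item in the principal case, $g'_t\leq40\,g$ and $\bar g'_t\geq\bar g/40$ outside $\{|x|\leq t\}$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section.

\subsection{Approximate solutions}
In the principal case, the position of the surgery has to be adjusted. Put $E=\R^c$ in that case and $E=0$ in the corner case, and let $p\in E$ be small.

For $E=0$, set $g_p=g$ and $|e|_p=1$. Otherwise, let $|e|_p$ be the length of $e$ at $x=p$, and set
\[
g_p=|e|_p^{-2}\,\phi_p^*g .
\]
Here $\phi_p$ is a smooth family of equivariant diffeomorphisms, supported in the tube and acting only on $x$, with $\phi_0=\mathrm{id}$ and $\phi_p(0)=p$. We choose it so that $x$ remains a normal coordinate system for $\bar g_p$ near $0$. In both cases $g_p$ is Einstein with constant $\lambda_p=|e|_p^2\lambda$, and $e$ has unit length for $g_p$ at $x=0$.

From now on we rescale the coordinates $(x,y)$ by $t$, so that the circle collapses over $|x|=1$. Let $\rho=|x|$ for $1\leq|x|\leq\varepsilon/t$, and $\rho=\varepsilon/t$ on the rest of $Z_t$. On the tube,
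\begin{equation}\label{eq:taylor}
t^{-2}g_p=g_p^0+a,\qquad g_p^0=|dx|^2+G_p(0),\qquad a=t\gamma_p+O(t^2\rho^2),
\end{equation}
where $\gamma_p$ is linear in $x$. In the principal case, $\gamma_p=\sum_ix_i\,\partial_iG_p(0)$, with the derivatives taken before rescaling. We fix $\varepsilon$ so that $|a|\leq1/100$. All constants below are independent of $t$ and $p$.

With $e_p^\flat=G_p(0)(e,\cdot)$, define
\[
b=\big((1+w)^{4/m}-1\big)|dx|^2+(N^2-1)(e_p^\flat)^2=O(\rho^{-m}),\qquad g_p^1=g_p^0+b .
\]
Let $\fb'=\ker e_0^\flat$. By \eqref{eq:newideal}, $\Sigma\times\fb'$ is a transversal for $\h_t$, related to the old one by $y=\tau e+y'$. On it, $g_0^1$ is the product of $g_\Sigma$ with a flat metric. For general $p$, the metric $g_p^1$ is the pullback of such a product under $\tau\mapsto\tau+e_p^\flat(y')$. In particular, it is smooth across $|x|=1$ and Ricci-flat.

Choose cutoff functions with $\chi=0$ on $[0,2]$, $\chi=1$ on $[3,\infty)$, $\eta=1$ on $[0,\varepsilon/2]$, and $\eta=0$ on $[3\varepsilon/4,\infty)$. Our approximate solution is
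\[
\hat g_{t,p}=g_p^0+\chi(\rho)\,a+\eta(t\rho)\,b
\]
on the tube, and $t^{-2}g_p$ elsewhere. We form $\mathcal E$, $L$ and $\mathcal P$ with this reference metric and with the constant $t^2\lambda_p$.

\begin{lemma}\label{lem:error}
We have $\mathcal E(\hat g_{t,p})=O(t\rho^{-m-1})$, and the same bound holds for each derivative in $p$. On $\rho\leq\varepsilon/2t$,
\begin{equation}\label{eq:error}
\mathcal E(\hat g_{t,p})=t\,\Ric'_{g_p^1}(\chi\gamma_p)+O(t^2\rho^{-m}).
\end{equation}
\end{lemma}
\begin{proof}
On $\rho\leq3$, expand around the Ricci-flat metric $g_p^1$. On $\rho\geq\varepsilon/2t$, expand around the Einstein metric $t^{-2}g_p$; the error there is $O(\rho^{-m-2})$, and $\rho^{-1}\leq Ct$.

In between, we use that $g_p^0$ and $g_p^0+b$ are Ricci-flat and $g_p^0+a$ is Einstein. This gives
\[
\mathcal E(\hat g_{t,p})=\int_0^1\!\!\int_0^1\Ric''_{g_p^0+sa+s'b}(a,b)\,ds\,ds'-t^2\lambda_pb .
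\]
The integrand is $O(\rho^{-2}\cdot t\rho\cdot\rho^{-m})$, and the formula can be differentiated in $p$. Replacing the argument $a$ by $t\gamma_p$ and dropping $sa$ from the base point changes the integral by $O(t^2\rho^{-m})$. The integral then equals $t\Ric'_{g_p^1}(\gamma_p)-t\Ric'_{g_p^0}(\gamma_p)$. The last term vanishes because $\gamma_p$ is linear.
\end{proof}

\subsection{The linear estimate}
Near each point, the metric $\rho^{-2}\hat g_{t,0}$, with $\rho$ frozen at that point, has uniformly bounded geometry on a transversal ball of fixed radius. Here we use $\Sigma\times\fb'$ for $\rho\leq3$, and the old transversals elsewhere. Let $\|h\|_{k,\gamma}$ be the supremum of $\rho^\gamma$ times the scale-invariant $C^{k,\alpha}$ norm of $h$ on these balls, with pointwise norms taken in $\hat g_{t,0}$. We use $\|\cdot\|_{2,1/4}$ for the unknowns and $\|\cdot\|_{0,9/4}$ for the equations. Since $m\geq1$, Lemma \ref{lem:error} gives
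\begin{equation}\label{eq:errornorm}
\|\partial_p^k\,\mathcal E(\hat g_{t,p})\|_{0,9/4}\leq C_k\,t^{3/4}.
\end{equation}

Let $\psi_i=(1-\chi)k_i$ for $1\leq i\leq\dim E$. Integrals of $y'$-independent quantities are taken over $\Sigma\times\{0\}$. The matrix $\int\langle\psi_j,k_i\rangle$ is positive definite, because the $k_i$ are analytic and linearly independent.

\begin{lemma}\label{lem:linear}
For small $t$ and $p$, the operator
\[
(h,\xi)\longmapsto\Big(\tfrac12Lh-\sum_i\xi_i\psi_i,\ \Big(\int\langle h,\psi_i\rangle\Big)_i\Big),\qquad\xi\in E,
\]
and the operator $Q$ are invertible in these norms, with uniformly bounded inverses.
\end{lemma}
\begin{proof}
The operators vary by $O(|p|)$ in norm, so we may take $p=0$. They have index zero by Lemma \ref{lem:fredholm}, so a uniform lower bound suffices. Suppose that $t_j\to0$ and $\|h_j\|_{2,1/4}+|\xi_j|=1$, while the images tend to zero.

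A subsequence converges locally on $\Sigma\times\fb'$ to a pair $(h,\xi)$ with
\[
\tfrac12\Delta_Lh=\sum_i\xi_i\psi_i,\qquad\int\langle h,\psi_i\rangle=0,\qquad\|h\|_{2,1/4}\leq1 .
\]
Pairing the first equation with $k_i$ and integrating by parts gives $\xi=0$. The components of $h$ involving $\fb'$ are decaying harmonic functions and $1$-forms on $\Sigma$, so they vanish by the maximum principle. By Proposition \ref{prop:kernel}, $h$ is then a combination of the $k_i$. In the principal case, the orthogonality conditions force $h=0$. In the corner case, $h=0$ because $\C^2$ has no nonzero $T^2$-invariant vector.

By the Schauder estimates, there are now points at which $\rho^{1/4}|h_j|$ is bounded below, and at which $\rho=\rho_j\to\infty$. After passing to a subsequence, there are two cases.

If $t_j\rho_j\to0$, rescale by $\rho_j$. The components of $\rho_j^{1/4}h_j$ converge to harmonic functions on $\R^c\setminus\{0\}$ that are bounded by $C|x|^{-1/4}$ and are not all zero. Since $1/4<c-2$, the singularity is removable. This contradicts Liouville's theorem.

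Otherwise, return to the scale of $g$. The tensors $t_j^{-1/4}h_j$, regarded as endomorphisms, converge on $Z\setminus O$ to a nonzero solution of $L_gh=0$ with $|h|\leq C\operatorname{dist}(\cdot,O)^{-1/4}$. The singularity is again removable, which contradicts nondegeneracy.

The same argument applies to $Q$. Its first limit is a decaying solution of $\nabla^*\nabla W=0$, which vanishes by the maximum principle.
\end{proof}

\subsection{The balancing condition}
In the principal case, let $k_{i,p}$ be the Hessian of $u_i$ with respect to $g_p^1$.

\begin{lemma}\label{lem:force}
There is a constant $C_c>0$ such that
\[
F_i(p)\coloneqq\int_\Sigma\big\langle\Ric'_{g_p^1}(\chi\gamma_p),k_{i,p}\big\rangle=-C_c\,\partial_i\log(\Phi_e\circ\phi_p)(0),
\]
where the derivative is taken in the original coordinates. In particular, $F(0)=0$ and $dF(0)$ is invertible.
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the linearization of $\Ric-\frac12\mathrm{scal}\,g$ at $g_p^1$ in the direction $\chi\gamma_p$. It is divergence-free and $O(\rho^{-m-1})$. Since $k_{i,p}$ is trace-free, $F_i$ is the flux of $\mathcal G(\nabla u_i,\cdot)$ at infinity. In this flux we may replace $\nabla u_i$ by $\partial_i$.

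For a metric $\bar g+G$, with $V=\sqrt{\det G}$, the horizontal part of the Ricci tensor is
\[
\Ric(\bar g)_{ij}-\nabla_i\nabla_j\log V-\tfrac14\tr(G^{-1}\partial_iG\,G^{-1}\partial_jG),
\]
and the trace of the vertical part is $-\Delta V/V$, where $\Delta=\tr\nabla^2$. In a $G_p(0)$-orthonormal basis of $\fb$ starting with $e$, the vertical part of $g_p^1$ is $\operatorname{diag}(N^2,1,\dots,1)$. Let $v=\log N$, and let $f$ and $q$ be the variations of $\log V$ and $\log|e|$. On $\rho\geq3$, the horizontal part of $\mathcal G$ is then
\[
-\nabla^2f-dv\otimes dq-dq\otimes dv+\big(\Delta f+\langle dv,df+dq\rangle\big)\bar g .
\]
Here $\bar g=\exp(2\omega)|dx|^2$, with $\omega=\frac2m\log(1+w)$.

The functions $f$ and $q$ differ by $O(\rho^{1-m})$ from the linear functions $f^0=\frac12\tr\gamma_p$ and $q^0=\frac12\gamma_p(e,e)$. Put $f^1=f-f^0$, and denote Euclidean derivatives by subscripts. Up to $O(\rho^{-2m-1})$,
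\begin{align*}
\mathcal G_{ij}={}&-f^1_{ij}+f^1_{ll}\,\delta_{ij}+\omega_if^0_j+\omega_jf^0_i+(m-1)\,\omega_lf^0_l\,\delta_{ij}\\
&-v_iq^0_j-v_jq^0_i+v_l(f^0_l+q^0_l)\,\delta_{ij}.
\end{align*}
The first two terms equal $\partial_l(\delta_{ij}f^1_l-\delta_{il}f^1_j)$. The expression in parentheses is skew in $j$ and $l$, so these terms have no flux through spheres.

For the other terms, note that $\rho^{m+1}\partial_\rho\omega\to-2$ and $\rho^{m+1}\partial_\rho v\to2m$, and that the spherical mean of $x_ix_j/\rho^2$ is $\delta_{ij}/c$. The spherical mean of $\rho^{m}\mathcal G_{ij}x_j$ therefore tends to
\[
-2\Big(1+\frac mc\Big)f^0_i+2m\Big(\frac{f^0_i}c-q^0_i\Big)=-2\,(f^0_i+m\,q^0_i).
\]
By \eqref{eq:potential} and \eqref{eq:taylor}, this proves the formula. The last assertion follows because $O$ is a nondegenerate critical point of $\Phi_e$.
\end{proof}

\subsection{Solving the equation}
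\begin{proof}[Proof of Theorem \ref{thm:surgery}]
\emph{Step 1: reduction to finite dimensions.} Write
\[
\mathcal P(p,h)=\mathcal E(\hat g_{t,p})+\tfrac12Lh+\mathcal N(p,h).
\]
For small $h$ we have $|\mathcal N|\leq C\rho^{-5/2}\|h\|_{2,1/4}^2$. By \eqref{eq:errornorm} and $\rho\geq1$, the derivatives of $\mathcal P$ in $(p,h)$ of any fixed order are bounded uniformly in $t$, on a fixed small ball. Lemma \ref{lem:linear} and the contraction principle now give $h(p)$ and $\xi(p)$, for $p$ in a fixed small ball, with
\begin{equation}\label{eq:reduced}
\mathcal P(p,h(p))=\sum_i\xi_i(p)\psi_i,\qquad\|h(p)\|_{2,1/4}+|\xi(p)|\leq Ct^{3/4},
\end{equation}
and with $\int\langle h(p),\psi_i\rangle=0$. Implicit differentiation bounds $\xi$ in $C^4$, uniformly in $t$. In the corner case we have already solved $\mathcal P=0$, and we go on to Step 3.

\emph{Step 2: the choice of $p$.} Pair \eqref{eq:reduced} with $\zeta k_{i,p}$, using the metric $g_p^1$. Here $\zeta$ is a cutoff equal to $1$ for $\rho\leq\varepsilon/4t$ and to $0$ for $\rho\geq\varepsilon/2t$. After integration over the angles, $|k_{i,p}|\vol_\Sigma\leq C\,d\rho$. The three terms of $\mathcal P$ contribute as follows.
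\begin{itemize}
\item By \eqref{eq:error}, the first contributes $tF_i(p)+O(t^2|\log t|)$.
\item On the support of $\zeta$, we have $|(L-\Delta_L^{g_p^1})h|\leq Ct^{7/4}\rho^{-5/4}$. Also, $\Delta_L^{g_p^1}(\zeta k_{i,p})$ is $O(\rho^{-m-3})$ and is supported where $\rho$ is comparable to $1/t$. After integration by parts, the second term thus contributes $O(t^{7/4})$.
\item The third contributes $O(t^{3/2})$.
\end{itemize}
Consequently,
\[
\Gamma(p)\,\xi(p)-tF(p)=O(t^{3/2}),\qquad\Gamma_{ij}(p)=\int\langle\psi_j,k_{i,p}\rangle,
\]
uniformly in $p$. The matrix $\Gamma(p)$ is smooth, invertible and independent of $t$.

The left-hand side is bounded in $C^4$. By the inequality $\|u\|_{C^1}\leq C\|u\|_{C^0}^{3/4}\|u\|_{C^4}^{1/4}$, it is $O(t^{9/8})$ in $C^1$. Hence $t^{-1}\Gamma\xi\to F$ in $C^1$. By Lemma \ref{lem:force}, there are points $p=p_t\to0$ at which $\xi=0$ and $d\xi$ is invertible.

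\emph{Step 3: the Einstein equation.} Let $g'=\hat g_{t,p}+h(p)$. The operator $Q_{g'}$ differs from $Q_{\hat g_{t,p}}$ by $O(t^{3/4})$ in norm, so it is invertible by Lemma \ref{lem:linear}. By \S\ref{sec:calculus}, $g'$ is Einstein and $\beta_{\hat g_{t,p}}h(p)=0$.

Put $g'_t=t^2|e|_p^2\,g'$, which has Einstein constant $\lambda$. Statement (i) follows from \eqref{eq:reduced} and $p_t\to0$. So does (ii), since $1\leq(1+w)^{4/m}\leq16$, $N\leq1$ and $|a|\leq1/100$.

\emph{Step 4: nondegeneracy.} Lemma \ref{lem:linear} remains true with $\partial_h\mathcal P(p,h(p))$ in place of $\frac12L$. So the image of $\partial_h\mathcal P$ and the $\psi_i$ together span all $C^{0,\alpha}$ symmetric $2$-tensors. Differentiating \eqref{eq:reduced} in $p$, and using that $d\xi$ is invertible, shows that each $\psi_i$ lies in the image of the total derivative of $\mathcal P$. The total derivative is therefore onto.

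Since $\beta_{\hat g_{t,p}}h(p)=0$, formula \eqref{eq:linearization} shows that every element of its image has the form
\[
\tfrac12L_{g'}\dot g+\delta^*_{g'}W+\dot\lambda\,g',\qquad\dot\lambda\in\R .
\]
As $Q_{g'}$ is invertible, \eqref{eq:commute} puts all three terms in the image of $L_{g'}$. Thus $L_{g'}$ is onto, and it is injective by Lemma \ref{lem:fredholm}.
\end{proof}

\section{Applications}

\subsection{Spheres and their surgeries}
We start from $S^5\subset\C^3$, $S^7\subset\C^4$ or $S^3\times S^3\subset\C^4$. In each case we take the coordinatewise torus action, $\sigma$ equal to complex conjugation, and $\h=0$. These pairs have $\ell=r$ and are coloured by the identity map.

\begin{lemma}\label{lem:start}
The standard metrics on these three pairs are nondegenerate.
\end{lemma}
\begin{proof}
On the unit sphere $S^n$, the operator $L$ acts as $\nabla^*\nabla+2$ on trace-free tensors and as $\nabla^*\nabla-2(n-1)$ on the trace. The spectrum on functions begins with $0,n,2(n+1)$. So $L$ is injective for $n\geq3$.

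On $S^3\times S^3$, the same formulas, with $n=3$, apply to tensors along either factor. The spectrum on functions begins with $0,3,6$, and so omits $4$. On mixed tensors, $L=\nabla^*\nabla$, and no nonzero mixed tensor is parallel. So $L$ is again injective.

If $QW=0$, then $\delta^*W=0$ by \eqref{eq:commute}, and $W$ is an invariant Killing field. Since $T$ is a maximal torus of the isometry group, $W\in\ft$. As $\sigma$ acts on $\ft$ by $-1$, we get $W=0$.
\end{proof}

\begin{lemma}\label{lem:topology}
Each of the following properties passes from $(Z,\h)$ to $(Z_t,\h_t)$.
\begin{enumerate}
\item The pair is coloured, with $r\geq3$.
\item $Z$ is simply connected.
\item $Z$ is $2$-connected, provided the surgery is of corner type.
\item $TZ$ is $T$-equivariantly isomorphic to $Z\times\C^\ell$, after adding trivial real line bundles to both.
\end{enumerate}
\end{lemma}
\begin{proof}
The new isotropy sets are $\{\ell+1\}$ and, in the corner case, $\{i,\ell+1\}$ for $i\in I$. For (i), give $\ell+1$ a colour that is not used on $I$.

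Let $W$ be the complement of the open tube in $Z$, so that $Z_t\cong\partial(W\times D^2)$. If $Z$ is simply connected, so is $W$, because $c\geq3$. Van Kampen's theorem then gives (ii). In the situation of (iii) we have $c=4$, and hence $H_2(W)=0$. Also, $H_3(W\times D^2,Z_t)\cong H_1(W,\partial W)=0$. The exact sequence of the pair gives $H_2(Z_t)=0$.

Finally, $Z_t$ is equivariantly diffeomorphic to a regular level set of an invariant function on $Z\times\C$. This gives (iv).
\end{proof}

\subsection{Dimensions five and six (corner orbits)}
\begin{proof}[Proof of Theorem \ref{thm:five}]
By Barden \cite{Bar} in case (i), and Oh \cite{Oh} in case (ii), $M$ is determined up to diffeomorphism within its class by $k=b_2(M)$ and by whether $w_2(M)$ vanishes. For $k=0$ it is $S^5$ or $S^3\times S^3$. Assume $k\geq1$.

Start with $S^5$, where $r=3$, or with $S^3\times S^3$, where $r=4$. Both have orbits of corner type, and a surgery at such an orbit creates two new ones. By Lemma \ref{lem:start}, we can therefore apply Theorem \ref{thm:surgery} $k$ times. We obtain a nondegenerate Einstein metric on a coloured pair $(Z,\h)$ with $\ell=r+k$ and $Z$ $2$-connected.

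Consider the manifolds $M_j=Z/H_j$ of Proposition \ref{prop:integration}. They carry effective $T^r$-actions, and
\[
H_2(M_j;\Z)\cong\pi_1(H_j)\cong\Z^k,\qquad H^2(M_j;\Z)\cong\Z^\ell/A_j^{\top}\Z^r .
\]
By Lemma \ref{lem:topology}(iv), $TM_j$ is stably the sum of the line bundles associated with the $\ell$ coordinate characters. Hence $w_2(M_j)$ is the class of $(1,\dots,1)$ modulo $2$. In other words, $M_j$ is spin exactly when some linear form on $\F_2^r$ takes the value $1$ on every column of $\bar A$.

This holds if $\bar A$ is the matrix of the colouring. For the non-spin case, let $\{i,i'\}$ be the isotropy set of the last surgery, and replace the last column by the sum of columns $i$ and $i'$. These two are distinct basis vectors, so the matrix is still good. Its first $r$ columns form the standard basis. The only candidate for the linear form is therefore the sum of the coordinates, which vanishes on the last column.

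For the appropriate choice of $\bar A$, every $M_j$ is thus diffeomorphic to $M$. Proposition \ref{prop:integration}(ii) completes the proof.
\end{proof}

\subsection{A limit with infinitely many holes (principal orbits)}
We now start from the round metric $g_0$ on $S^7$, so that $r=4$, $c=3$ and $m=1$. The orbit space $B_0$ is a convex spherical simplex, with coordinates $s_i=|z_i|^2$ satisfying $\sum s_i=1$. A surgery at a principal orbit removes a small ball from the orbit space. After any number of such surgeries, all free orbits are of principal type. Moreover, we may always take for $\fb$ the Lie algebra $\R^4$ of the original torus.

Call an interior point $x$ of the orbit space \emph{admissible} for a metric if there is $e\in\R^4\setminus\{0\}$ such that:
\begin{itemize}
\item $x$ is a nondegenerate critical point of $\Phi_e$;
\item the map $e'\mapsto d\log\Phi_{e'}(x)$ is a submersion at $e$.
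\end{itemize}
By the implicit function theorem, this is an open condition on the $2$-jet of $G$ at $x$. A compact set of admissible points therefore stays admissible under $C^2$-small changes of the metric.

\begin{lemma}\label{lem:admissible}
Every point of $B_0$ with all $s_i>1/5$ is admissible for $g_0$.
\end{lemma}
\begin{proof}
We have $2\log\Phi_e=\sum_i\log s_i+\log\sum_is_ie_i^2$. The Hessian of this function in the affine coordinates $s_i$ is negative definite. Its differential is
\[
\sum_i\Big(\frac1{s_i}+\frac{e_i^2}{|e|^2}\Big)ds_i,\qquad|e|^2=\sum_is_ie_i^2 .
\]
For $e_i=\sqrt{5-1/s_i}$ we get $|e|=1$, and the differential equals $5\sum ds_i=0$.

Since all $e_i\neq0$, the map $e\mapsto(e_i^2/|e|^2)_i$ is a submersion at $e$ into the hyperplane $\{v\in\R^4:\sum s_iv_i=1\}$. This hyperplane projects isomorphically onto the cotangent space $\R^4/\R(1,1,1,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
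Distances and volumes in $B_0$ refer to $\bar g_0$ unless stated otherwise. Fix a closed ball $\Lambda_0\subset\{s_i>1/5\text{ for all }i\}$.

\emph{Step 1: the induction.} We construct nondegenerate Einstein metrics $g_j$, with constant $6$, on simply connected coloured pairs with orbit spaces
\[
B_j=B_0\setminus(D_1\cup\dots\cup D_j).
\]
Each hole $D_i$ will be a smooth open ball around a point $x_i$, with closure inside an open metric ball $V_i$ centred at $x_i$. We require the following.
\begin{enumerate}[label=(\alph*)]
\item The closures of the $V_i$ are disjoint and lie in the interior of $\Lambda_0$, and $\vol V_i\leq4^{-i}\vol\Lambda_0$.
\item Every point of $\Lambda_j=\Lambda_0\setminus(V_1\cup\dots\cup V_j)$ is admissible for $g_j$.
\item Outside $V_j$, the metrics $g_j$ and $g_{j-1}$ agree up to a factor $\exp(2^{-j})$. Over $V_j\setminus\overline{D_j}$, we have $g_j\leq40\,g_{j-1}$ and $\bar g_j\geq\bar g_{j-1}/40$.
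\item Any two points of $\partial D_j$ are joined within $\partial D_j$ by a path of length at most $10$ times their distance in $B_0$.
\item For $j\geq2$, the distance from $x_j$ to $\{x_1,\dots,x_{j-1}\}$ is at least half the maximum of that distance over $\Lambda_{j-1}$.
\end{enumerate}
The interior of $\Lambda_{j-1}$ is dense in $\Lambda_{j-1}$. So we can choose an interior point $x_j$ satisfying (e), and then a ball $V_j$ satisfying (a). By (b) at the previous stage, or by Lemma \ref{lem:admissible} if $j=1$, Theorem \ref{thm:surgery} applies at $x_j$. For small $t$, its conclusions (i) and (ii) give (b) and (c).

The hole $D_j$ is the geodesic ball of radius $t$ for $\bar g_{j-1}$. By (c), that metric agrees with $\bar g_0$ on $V_j$ up to a factor $3$. So (d) also holds for small $t$. The topological conditions are preserved by Lemma \ref{lem:topology}.

\emph{Step 2: the limit.} Each point lies in at most one $V_i$. By (c), we therefore have, for all $j$,
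\begin{equation}\label{eq:uniform}
\bar g_0/120\leq\bar g_j\leq120\,\bar g_0\ \text{ and }\ G_j\leq120\,G_0\ \text{ on }B_j,\qquad G_j\geq G_0/3\ \text{ on }\Lambda_j .
\end{equation}
Join two points of $B_j$ by a minimizing segment in $B_0$, and use (d) to divert it around the holes that it meets. This multiplies its length by at most $10$. The length metrics $d_j$ of $(B_j,\bar g_j)$ are thus uniformly bi-Lipschitz to the distance of $B_0$.

Put $X=\bigcap B_j$ and $\Lambda=\bigcap\Lambda_j$. The diameters of the holes tend to zero and $\partial D_i\subset X$, so $B_j\to X$ in the Hausdorff sense. By the Arzel\`a--Ascoli theorem, along a subsequence the $d_j$ converge uniformly on $X\times X$ to a metric $d$, which is bi-Lipschitz to the distance of $B_0$. This proves (i).

Along a further subsequence, the probability measures $\mu_j$ of $B_j$ converge weakly to a measure $\mu$ on $X$. Then $(B_j,d_j,\mu_j)\to(X,d,\mu)$. By Proposition \ref{prop:integration}, each $B_j$ with $j\geq1$ is a measured limit of closed simply connected $7$-manifolds with $\Ric=6g$. A diagonal argument shows that $X$ is such a limit too.

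\emph{Step 3: the set $\Lambda$.} By (a), $\vol\Lambda\geq\frac23\vol\Lambda_0$, so $\mathcal H^3(\Lambda)>0$. By \eqref{eq:uniform}, the numbers $\mu_j(\Lambda)$ have a positive lower bound. Since $\Lambda$ is closed, $\mu(\Lambda)\geq\limsup\mu_j(\Lambda)>0$.

Let $x\in\Lambda$. If $x$ had distance at least $\epsilon>0$ from all the $x_i$, then (e) would make the sequence $(x_i)$ $\epsilon/2$-separated. This is impossible in a compact space. As $x$ is not itself one of the $x_i$, it is an accumulation point of them. Every neighbourhood $U$ of $x$ in $X$ therefore contains infinitely many of the spheres $\partial D_i$.

The winding number around $x_l$ defines a homomorphism $H_2(U;\Z)\to\Z$, which takes the value $\delta_{il}$ on $\partial D_i$. So these spheres are linearly independent in $H_2(U;\Z)$, and (ii) follows.
\end{proof}

\section{Related problems}

\subsection*{Measure versus density}
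The set $X\setminus\Lambda$ is open and dense in $X$, and it is a topological manifold with boundary. In this respect our example is weaker than those of \cite{HNW,Zho}, which have no manifold points. We do not decide whether every limit of Einstein manifolds contains an open \emph{dense} manifold. Products with round spheres extend conclusion (ii) of Theorem \ref{thm:limit}, for the limit measure, to sequences of every dimension $n\geq9$. We do not know the smallest possible dimension.

\subsection*{Torsion in dimension five}
Theorem \ref{thm:five} does not address simply connected $5$-manifolds with torsion in $H_2$. Some of these carry Sasaki--Einstein metrics \cite{BG}. To start the surgery from such a metric, one would first need a nondegeneracy statement for it, which we do not have.

\appendix
\section{Decaying Jacobi fields on the Schwarzschild manifold}\label{app}

We use the following standard fact about the Euclidean Laplacian $\Delta_0$ on an exterior domain of $\R^c$. If $u$ has polynomial growth and $\Delta_0u=O(|x|^{\gamma-2})$ with $\gamma\notin\Z$, then
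\begin{equation}\label{eq:asymptotics}
u=(\text{harmonic polynomial})+O(|x|^{\gamma}+|x|^{-m}).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
By the Schauder estimates, the components of $k$ in the coordinates $(x,\tau)$ satisfy $\Delta_0k=O(|x|^{-m-9/4})$. So $k=O(|x|^{-m})$ by \eqref{eq:asymptotics}. The $1$-form $\beta k$ is harmonic and decays, so it vanishes. Hence $\Ric'(k)=0$. We first show that $k=\delta^*W$ for a smooth circle-invariant $W$. We treat separately the parts of $k$ that are odd and even under $\theta\mapsto-\theta$.

Put $s=\log|x|$. Then $(s,\theta)$ are polar coordinates on the factor $\R^2$ of $\Sigma$, and $N=\tanh(ms/2)$. Let $\bar g=(1+w)^{4/m}|dx|^2$.

\emph{The odd part.} It has the form $N^2(d\tau\otimes A+A\otimes d\tau)$, where $A=O(|x|^{-m})$ is a smooth invariant $1$-form on $\Sigma$ with $A(\partial_\tau)=0$. The linearized Einstein equation is $d^*_{\bar g}(N^3dA)=0$. Pair it with $A$ and integrate over $\{|x|\geq1\}$. The boundary terms vanish, because $N=0$ at $|x|=1$ and $A$ decays. Thus $dA=0$, and $A=df$ for an invariant function $f$. The odd part is then the Lie derivative of $g_\Sigma$ along $f\partial_\tau$.

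\emph{The even part.} It is a variation of the static pair $(\bar g,N)$. Following Agostiniani and Mazzieri \cite{AgMa}, we pass to the variables
\[
\tilde g=\Big(\frac{1-N^2}4\Big)^{2/m}\bar g,\qquad\varphi=\log\frac{1+N}{1-N}.
\]
In terms of the metric $\tilde g$, the static vacuum equations read
\begin{equation}\label{eq:cylinder}
\Delta\varphi=0,\qquad\Ric=\coth\varphi\,\Hess\varphi-\tfrac1m\,d\varphi\otimes d\varphi+\tfrac1m|d\varphi|^2\tilde g .
\end{equation}
For the Schwarzschild metric, $\tilde g=ds^2+g_{S^{c-1}}$ and $\varphi=ms$.

Let $\upsilon$ and $\mathcal S$ be the variations of $|d\varphi|^2$ and $\frac1m\Hess\varphi$. In the background, $|d\varphi|^2$ is constant and $\Hess\varphi=0$. So $\upsilon$ and $\mathcal S$ do not change when a Lie derivative is added to the variation. They are bounded on the cylinder as $s\to\infty$, because $k=O(|x|^{-m})$ and $1-N^2$ is comparable to $|x|^{-m}$.

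Bochner's formula and \eqref{eq:cylinder} give
\[
\Delta|d\varphi|^2=2|\Hess\varphi|^2+\coth\varphi\,\langle d|d\varphi|^2,d\varphi\rangle .
\]
After linearizing, each coefficient $y(s)$ of $\upsilon$ in spherical harmonics satisfies
\[
\Big(\frac{y'}{\sinh ms}\Big)'=\frac{\vartheta\,y}{\sinh ms},\qquad\vartheta\geq0 .
\]
Smoothness of the varied metric at $s=0$ fixes the value $|dN|=\kappa$ there, so $y(0)=0$. If $y\not\equiv0$, then after a change of sign, $y$ and $y'$ are both positive at some point. From that point on, $y'/\sinh ms$ is nondecreasing, so $y$ is unbounded. This contradiction shows that $\upsilon=0$.

Next we normalize the variation. Subtracting the Lie derivative along a smooth multiple of $s\partial_s$, we make the variation of $N$ vanish. The components mixing $\partial_s$ with the sphere are $s$ times smooth functions of $s^2$ and the angles. Integrating in $s$, we remove them using a smooth vector field tangent to the spheres. Since $\upsilon=0$, the variation of $\tilde g$ is now a family $\dot h(s)$ of tensors on $S^{c-1}$, which is even in $s$. Moreover, $\mathcal S=\frac12\dot h'$.

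The first equation of \eqref{eq:cylinder} and the Codazzi equation show that each $\mathcal S(s)$ is trace-free and divergence-free. The tangential part of \eqref{eq:cylinder} linearizes to
\begin{equation}\label{eq:tangential}
(\Ric'_{S^{c-1}}-m)\,\dot h=\mathcal S'+m\coth(ms)\,\mathcal S .
\end{equation}
Differentiating in $s$, we obtain
\[
\mathcal S''+m\coth(ms)\,\mathcal S'=\Big(\nabla^*\nabla+2+\frac{m^2}{\sinh^2ms}\Big)\mathcal S,\qquad\mathcal S(0)=0,
\]
where $\nabla^*\nabla$ acts on the sphere.

Let $y$ be a coefficient of $\mathcal S$ in eigentensors of $\nabla^*\nabla$, and suppose $y\not\equiv0$. After a change of sign, $y$ and $y'$ are both positive at some $s_0>0$. For $s\geq s_0$ we then have $(y'\sinh ms)'\geq2y(s_0)\sinh ms$, so $y$ is unbounded. Hence $\mathcal S=0$. By \eqref{eq:tangential}, $\dot h$ is an $s$-independent solution of the linearized Einstein equation on the round sphere. It is therefore a Lie derivative, by the infinitesimal rigidity of round spheres \cite[Chapter 12]{Bes}.

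\emph{Conclusion.} We have shown that $k=\delta^*W$, with $W$ smooth and circle-invariant. Moreover, $\nabla^*\nabla W=2\beta k=0$. The tensor $\nabla^2W$ is a linear expression in $\nabla k$ and $\mathrm{Rm}*W$, and $\mathrm{Rm}=O(|x|^{-m-2})$. Integrating along radial geodesics gives $|W|\leq C|x|$.

By \eqref{eq:asymptotics}, $W$ is linear in $x$ up to $O(|x|^{1/2})$. Since $\delta^*W$ decays, the linear part is an infinitesimal rotation of $\R^c$. This is a Killing field of $\Sigma$, and we subtract it. A second application of \eqref{eq:asymptotics} shows that $W$ is constant up to $O(|x|^{-1/2})$.

After we subtract a combination of the $du_i$ and of the Killing form $N^2d\tau$, a decaying harmonic $1$-form remains. It vanishes by the maximum principle. Hence $k$ is a combination of the $\Hess u_i$.
\end{proof}

\end{document}
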